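\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\SSS}{\mathsf{SSS}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}

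\title{Sector Theory of Commuting Projector Models\\ The Anyon Sectors Form a Drinfeld Center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider any periodic commuting projector Hamiltonian on the plane that has local topological quantum order. We prove that its finite anyon sectors form the Drinfeld center of a unitary fusion category, as a braided $\rm C^*$-tensor category. The classification obtained by Bols and Kj\ae r for Levin-Wen models therefore holds for this whole class, and no member of the class has a chiral anyon theory. We assume no string-net structure, entropy axiom, gapped boundary or Haag duality. We also remove irreducibility from the classification: a representation satisfies the superselection criterion if and only if it has positive energy, if and only if it is a direct sum of irreducible anyon representations.
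\end{abstract}

\section{Introduction}

Sector theory describes the anyons of a two-dimensional spin system by the representations of its observable algebra that look like the vacuum outside every cone \cite{DHR,BF,Naa}. Given a weak form of Haag duality, these representations form a braided $\rm C^*$-tensor category which is an invariant of the gapped phase \cite{Oga}. The general construction does not say which categories occur. It does not even show that anyon types are finite in number or have antiparticles.

The category has been computed for solvable families, starting with the quantum double models \cite{Naa,BV,BHNV}. For the Levin-Wen model \cite{LW} over a unitary fusion category $\cC$, Bols and Kj\ae r matched the irreducible sectors with the simple objects of the Drinfeld center $Z(\cC)$ \cite{BK1}. They then promoted this bijection to a braided equivalence, leaving open the structure of the infinite sectors \cite{BK2}. For states obeying the entanglement bootstrap axioms, Kato and Ogata matched the irreducible sectors and their fusion spaces with those of the bootstrap, and obtained conjugates and Haag duality \cite{KO}. They do not determine which categories arise. Other recent proofs of Haag duality are in \cite{OPR,NPW,LvL}.

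It has long been expected that commuting projector models can only realize Drinfeld centers. This goes back to Kitaev's observation that they carry no edge energy current \cite{Kit}. It is known for translation invariant Pauli stabilizer models \cite{Haah21,RY}, and for bootstrap states that are assumed to admit a gapped boundary \cite{KR}. We prove it for all periodic commuting projector models with local topological quantum order (LTQO). We also classify their reducible anyon representations and show that the superselection criterion is equivalent to positivity of the energy, a lattice counterpart of \cite{BF}. For Levin-Wen models this settles the question left open in \cite{BK2}. It also locates all infinite volume ground states in the anyon sectors, as \cite{CNN} did for abelian quantum doubles.

The proof first shows that the ground state constraints outside a finite set leave only a finite dimensional algebra of observables. We use the entropy count of Bravyi, Poulin and Terhal \cite{BPT} and the interaction algebras of Bravyi and Vyalyi \cite{BrV}. Closely related are Hastings' bound on the bond dimension of loop operators \cite{Has} and Haah's logical algebras \cite{Haah16}. Periodicity then makes all excitations mobile, by a pigeonhole argument familiar from stabilizer codes \cite{Bom,Haah21}, and we build string operators as sequential circuits in the manner of \cite{BK1}. The main new step is to impose the constraints on a half-strip and apply a conditional expectation that decouples its two sides. This violates only two constraints, so it produces an anyon representation, and a dimension count identifies the sector category with a center. The count is inspired by \cite{KLM}. Drinfeld centers were obtained for abstract spin chains, under structural hypotheses, in \cite{HJJY}.

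Section~\ref{sec:model} describes the models and states the main theorem. Section~\ref{sec:finite} analyses representations with finitely many excitations. Section~\ref{sec:strings} constructs string operators and derives Haag duality and the superselection criterion. Section~\ref{sec:modular} shows that the sector category is modular, and Section~\ref{sec:center} identifies it as a Drinfeld center.

\section{Commuting projector models and their anyon sectors}\label{sec:model}

\subsection{Local degrees of freedom}

Each site of $\Z^2$ carries the Hilbert space $\C^\nu$, with $\nu\ge2$. For $S\subset\R^2$ let $\cA_S^{\loc}$ be the algebra of operators supported on finitely many sites of $S$, let $\cA_S$ be its norm closure, and put $\cA=\cA_{\R^2}$. Distances are taken in the maximum norm. We write $B_r=[-r,r]^2$, $S^{+r}=S+B_r$ and $S^+=S^{+1}$. Where a set of sites is expected, we intersect with $\Z^2$. A \emph{rectangle} is a product of two finite intervals of $\Z$, and a \emph{face} is a $2\times2$ rectangle. Two sets of sites are at distance at least $2$ exactly when no face meets both.

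Write $x\in\cA_X\otimes\cA_Y$ as $\sum_jx_j\otimes y_j$ with linearly independent $y_j$. We call the $x_j$ the \emph{slices} of $x$ in $X$. If $x$ commutes with an operator supported outside $Y$, so do its slices.

\subsection{The Hamiltonian}

\begin{definition}\label{def:model}
A \emph{model} is a family of commuting operators $h_f\in\cA_f$, one for each face, whose kernel projections $P_f$ satisfy $1-P_f\le h_f\le J(1-P_f)$ for a constant $J$. With $P_X:=\prod_{f\cap X\ne\emptyset}P_f$, we require
\begin{equation}\tag{LTQO}
P_R\neq0\quad\text{and}\quad P_R\,\cA_R\,P_R=\C P_R\qquad\text{for every rectangle }R.
\end{equation}
The model is \emph{translation invariant} if the $h_f$ are translates of one another.
\end{definition}

\begin{remark}\label{rem:blocking}
Let $H=\sum_j(1-Q_j)$ be any periodic finite range Hamiltonian with commuting projections $Q_j$. Suppose there is $r$ such that, for each rectangle $R$, the product $\Pi$ of the $Q_j$ supported in $R^{+r}$ is nonzero and satisfies $\Pi\cA_R\Pi=\C\Pi$. This is axiom (LTO1) of \cite{JNPW}, a form of the condition in \cite{BHM}. Group large squares of sites into single sites, share each term equally among the faces containing its support, and multiply $H$ by $4$. The result is a translation invariant model. Grouping changes cones by a bounded amount, so Theorem~\ref{thm:main} applies to $H$.
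\end{remark}

The formula $P_RaP_R=\omega(a)P_R$ defines a state $\omega$ on $\cA$ with $\omega(P_f)=1$ for all $f$. In any representation,
\begin{equation}\label{eq:KL}
\langle\xi,a\eta\rangle=\omega(a)\langle\xi,\eta\rangle\qquad\text{if }a\in\cA_R,\ P_R\xi=\xi,\ P_R\eta=\eta .
\end{equation}
Hence $\omega$ is the only frustration free state, and it is pure. We let $\cA$ act on the GNS space $\cH$ of $\omega$, with cyclic vector $\Omega$, and call this the vacuum representation. By \eqref{eq:KL}, only multiples of $\Omega$ are fixed by all $P_f$. Put $\cR(S)=\cA_S''$. In an irreducible representation of $\cA$ each $\cA_S$ generates a factor, so $\cR(S)$ is a factor.

For finite $X$ let $H_X=\sum_{f\cap X\neq\emptyset}h_f$. The dynamics is $\alpha_t(a)=e^{itH_X}ae^{-itH_X}$ for $a\in\cA_X$.

\subsection{Classification of anyon sectors}

A \emph{cone} is an open angular sector of $\R^2$ with opening angle in $(0,2\pi)$. All representations are unital and act on nonzero separable Hilbert spaces.

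\begin{definition}
A representation $\pi$ is an \emph{anyon representation} if, for every cone $\Lambda$, its restriction to $\cA_\Lambda$ is unitarily equivalent to that of the vacuum representation. Its equivalence class is an \emph{anyon sector}. A representation $\pi$ has \emph{positive energy} if $\pi(\alpha_t(a))=e^{it\hat H}\pi(a)e^{-it\hat H}$ for some self-adjoint $\hat H\ge0$.
\end{definition}

We recall the sector category from \cite{Oga} and \cite[Section 2.2]{BK2}. Assume that the cone algebras are infinite and that \emph{bounded spread Haag duality} holds: for some $s$, we have $\cR(\Lambda^c)'\subset\cR(\Lambda^{+s})$ for all cones $\Lambda$. A representation $\rho$ on $\cH$ is \emph{localized} in $\Lambda$ if $\rho(a)=a$ for $a\in\cA_{\Lambda^c}$. A cone is \emph{allowed} if its closure contains no downward ray. The objects of $\SSS$ are the anyon representations localized in allowed cones. They extend to endomorphisms of the $\rm C^*$-algebra generated by the $\cR(\Lambda)$ with $\Lambda$ allowed, and are normal on each of these algebras. Morphisms are intertwiners and the tensor product is composition. The braiding is
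\begin{equation}\label{eq:braiding}
\varepsilon(\rho,\sigma)=\sigma(u^*)u ,
\end{equation}
where $u$ is a unitary intertwiner from $\rho$ to an object localized in a cone sufficiently far to the left of the cone of $\sigma$. The objects with finite dimensional endomorphism algebra form the full subcategory $\SSS_f$.

\begin{theorem}\label{thm:main}
Every translation invariant model has the following properties.
\begin{enumerate}
\item[(a)] The cone algebras are infinite and satisfy bounded spread Haag duality. There are a unitary fusion category $\cC$ and a unitary braided equivalence
\[ \SSS_f\simeq Z(\cC). \]
In particular, the irreducible anyon sectors correspond bijectively to $\Irr Z(\cC)$. Their number is bounded in terms of $\nu$ alone.
\item[(b)] A representation is an anyon representation if and only if it has positive energy, if and only if it is a direct sum of irreducible anyon representations.
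\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:LW}
The categories $\SSS_f$ of translation invariant models are exactly the Drinfeld centers of unitary fusion categories. For the Levin-Wen model over $\cC$, with irreducible anyon representations $\pi^X$ as in \cite{BK1}, every anyon representation and the GNS representation of every ground state has the form $\bigoplus_{X\in\Irr Z(\cC)}m_X\,\pi^X$ with $m_X\in\{0,1,\dots,\infty\}$.
\end{corollary}

Both statements are proved in Section~\ref{sec:proof}. They exclude, for instance, the chiral semion, Fibonacci and Ising anyon theories. We do not claim that $\omega$ is related to a Levin-Wen state by a finite depth circuit. Section~\ref{sec:finite} does not use translation invariance, but without it Haag duality can fail for commuting projector Hamiltonians \cite{WW}.

\section{Finitely excited representations}\label{sec:finite}

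\subsection{Holes and channels}

Let $\pi$ be a representation on $\cK$; we often suppress $\pi$. For a set of sites $X$, the \emph{hole}, put
\[ \cK(X)=\{\xi\in\cK:\ P_f\xi=\xi\text{ whenever }f\cap X=\emptyset\}, \]
and let $q_X\in\pi(\cA)''$ project onto this space. Note that $\cA_Y\cK(X)\subset\cK(X\cup Y)$. We call $\pi$ \emph{finitely excited} if $q_{B_L}\uparrow1$ as $L\to\infty$. The vacuum representation is finitely excited, and the property passes to subrepresentations and direct sums.

A \emph{channel} is a finite family $(k_i)$ in $\cA^{\loc}$ with $\sum k_i^*k_i=1$. It \emph{takes $X$ to $X'$} if $k_i\cK(X)\subset\cK(X')$ for all $i$, in every representation. Channels are composed by taking all products.

\begin{lemma}\label{lem:product}
If no face meets both $X$ and $Y$, then $\omega(ab)=\omega(a)\omega(b)$ for $a\in\cA_X$ and $b\in\cA_Y$.
\end{lemma}
\begin{proof}
We may take $X$ finite. The operator $P_XaP_X$ commutes with every $P_f$, so $P_Xa\Omega=\omega(a)\Omega$. Since $P_X$ commutes with $b$, we get $\omega(ba)=\langle b^*\Omega,P_Xa\Omega\rangle=\omega(a)\omega(b)$.
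\end{proof}

\subsection{Observables in the presence of a finite hole}

\begin{lemma}\label{lem:bar}
Let $R$ be a rectangle with $w$ rows, and let $Y$ be the union of its first and last columns. Then $V=\cA_R\Omega\cap\cH(Y)$ has dimension at most $\nu^{6(w+2)}$. The same holds with rows and columns exchanged.
\end{lemma}
\begin{proof}
Let $C$ consist of the first three and last three columns of $R^+$. Let $A=R^+\setminus C$, and let $O$ be the complement of $R^+$. Then $\cH=\cH_A\otimes\cH_C\otimes\cH_O$, and $\cA_O$ acts irreducibly on $\cH_O$. For $\xi,\eta\in V$ we have $\langle\xi,a\eta\rangle=\omega(a)\langle\xi,\eta\rangle$ when $a\in\cA_A$, by \eqref{eq:KL}, and when $a\in\cA_O$, by Lemma~\ref{lem:product}.

Entangle $V$ maximally with a reference system $Q$. In this pure state $Q$ is uncorrelated with $A$, and also with $O$. As in \cite{BPT}, the von Neumann entropies satisfy
\[ S_Q+S_A=S_{QA}=S_{CO}\le S_C+S_O,\qquad S_Q+S_O=S_{QO}=S_{AC}\le S_A+S_C . \]
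All are finite, and adding gives $\log\dim V=S_Q\le S_C\le6(w+2)\log\nu$.
\end{proof}

\begin{proposition}\label{prop:finite}
There is a function $c(\nu,n)$ such that $\dim q_X\pi(\cA)q_X\le c(\nu,|X|)$ for every finite $X$ and every representation $\pi$.
\end{proposition}
\begin{proof}
Put $q=q_X$. It suffices to bound $\dim q\cA_{B_L}q$ uniformly in large $L$. Let $I_1$ consist of $\pm L$ and the first coordinates of the sites of $X^+$. Define $I_2$ likewise from the second coordinates. Consider the grid $G=B_L\cap\big((I_1\times\Z)\cup(\Z\times I_2)\big)$.

\emph{Moving operators onto the grid.} The set $B_L\setminus G$ is a union of rectangles $R$ with $R^+\setminus R\subset G$ and $q\le P_R$. Let $x\in\cA_F$ with $F\supset R^+$ finite, and let $V\subset(\C^\nu)^{\otimes F}$ be the range of $P_R$. Let $\psi\in\cH_R\otimes\cH'$ be a minimal purification of $\omega|_{\cA_R}$. By \eqref{eq:KL}, which is the Knill-Laflamme condition \cite{KL}, there is an isometry $j:\cH'\otimes V\to\cH_{F\setminus R}$ with $\xi=(1\otimes j)(\psi\otimes\xi)$ for all $\xi\in V$. The operator $x'=j(1\otimes P_RxP_R)j^*\in\cA_{F\setminus R}$ satisfies $x'P_R=P_RxP_R$, so $qx'q=qxq$.

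Treating the rectangles in turn gives $q\cA_{B_L}q=q\cA_Gq$. Now multiply $x\in\cA_G$ on both sides by all $P_f$ for which $f$ meets $G$ but not $X$. This shows that every element of $q\cA_{B_L}q$ equals $xq$ for some $x\in\cA_{G^+}$ commuting with all $P_f$ with $f\cap X=\emptyset$.

\emph{Cutting the grid.} The set $G^+$ is the disjoint union of the junctions $I_1^+\times I_2^+$ and of horizontal and vertical bars. A horizontal bar is the product of a maximal interval of $[-L,L]\setminus I_1^+$ with a maximal interval of $I_2^+$, and vertical bars are defined symmetrically. The number of junction sites, the number of bars and their thicknesses are bounded in terms of $|X|$.

Let $R$ be a bar and let $Y$ be the union of its two ends, as in Lemma~\ref{lem:bar}. No face meets both $R$ and $X$, and a face that meets $R$ but not $Y$ is disjoint from $G^+\setminus R$. The slices of $x$ in $R$ therefore belong to
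\[ \mathcal S_R=\{y\in\cA_R:\ [y,P_f]=0\text{ whenever }f\cap Y=\emptyset\}. \]
As this holds for every bar, $x\in\cA_{I_1^+\times I_2^+}\otimes\bigotimes_R\mathcal S_R$. By Lemma~\ref{lem:bar}, the kernel of $y\mapsto y\Omega$ on $\mathcal S_R$ has a complement $V_R$ of bounded dimension. If $y$ is in this kernel, then $P_Ry^*yP_R=0$, so $yq=0$. The tensor factors commute with each other, so
\[ xq\in\Big(\cA_{I_1^+\times I_2^+}\otimes\bigotimes\nolimits_RV_R\Big)q . \]
The dimension of this space is bounded in terms of $\nu$ and $|X|$.
\end{proof}

\subsection{Filling rectangles}

For a rectangle $D$ with at least three rows and columns, let $\partial D\subset D$ be its outermost ring of sites and $\kappa(D)$ the set of its four corner sites.

\begin{lemma}\label{lem:fill}
For any set of sites $X$, some channel in $\cA_D$ takes $X$ to
\[ X'=(X\setminus D)\cup\big(\partial D\cap(X\cup\kappa(D))^+\big). \]
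The channel depends only on $D$ and $\partial D\cap X^+$.
\end{lemma}
\begin{proof}
The set $Y=\partial D\setminus X'$ is a union of straight segments $R_j$, at distance at least $2$ from each other and from $X$. Applying (LTQO) to each factor of a product $\prod y_j$ with $y_j\in\cA_{R_j}$ gives $P_YyP_Y=\omega(y)P_Y$ for all $y\in\cA_Y$. Moreover $P_Y$ fixes $\cK(X)$.

Let $\Gamma$ be the set of faces $f\not\subset D$ with $\emptyset\ne f\cap D\subset Y$. Let $\mathcal M\subset\cA_Y$ be the unital $*$-algebra generated by the slices in $D$ of the $P_f$ with $f\in\Gamma$. It commutes with $Q=\prod_{f\subset D}P_f$. The kernel of $m\mapsto mQ$ is $(1-z)\mathcal M$ for a central projection $z\in\mathcal M$. Since $zQ=Q$, we have $\omega(z)=1$. Hence $zP_Y=P_Y$, and $z$ fixes $\cK(X)$.

Every irreducible $\mathcal M$-module in $z\cH_D$ also occurs in $Q\cH_D$. So there are partial isometries $k_i\in\mathcal M'\cap\cA_D$ with $Qk_i=k_i$ and $\sum k_i^*k_i=z$. Add $1-z$, which annihilates $\cK(X)$, to obtain a channel. Let $\xi\in\cK(X)$ and $f\cap X'=\emptyset$. If $f\subset D$, then $P_fk_i=k_i$. Otherwise $f\in\Gamma$ or $f\cap D=\emptyset$, and in both cases $P_f$ fixes $\xi$ and commutes with $k_i$. Thus $k_i\xi\in\cK(X')$.
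\end{proof}

\subsection{Completeness}

\begin{proposition}\label{prop:complete}
There are at most $c(\nu,12)$ classes of irreducible finitely excited representations $(\pi_a,\cK_a)$, and $\dim\cK_a(X)<\infty$ for finite $X$. Every finitely excited representation is a direct sum of copies of the $\pi_a$. Every anyon representation is finitely excited.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:finite}, $q_X\pi(\cA)''q_X$ is finite dimensional, so $q_X$ is a finite sum of minimal projections of $\pi(\cA)''$. In particular it has finite rank if $\pi$ is irreducible. If $q_{B_L}\uparrow1$, then $\pi(\cA)''$ is a direct sum of type I factors, and $\pi$ is a direct sum of irreducibles.

Take $k$ inequivalent irreducible finitely excited representations, and a finite $X$ with $q_X\ne0$ in each. Lemma~\ref{lem:fill} for a large rectangle gives a set $X'$ of $12$ sites with $q_{X'}\neq0$ in each. Proposition~\ref{prop:finite} for their direct sum gives $k\le c(\nu,12)$.

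The last claim refines \cite{BV,BK1}. For a cone $\Lambda$, the projections
\begin{equation}\label{eq:tail}
p_L^\Lambda=\prod_{f\subset\Lambda\setminus B_L}P_f\in\cR(\Lambda)
\end{equation}
increase to $1$, since $p_L^\Lambda$ fixes $\cA_{B_L}\Omega$. By unitary equivalence, the corresponding projections increase to $1$ in any anyon representation. Choose overlapping half-planes $\Lambda_1,\Lambda_2$ such that each face lies in one of them. Then $q_{B_L}=p_L^{\Lambda_1}p_L^{\Lambda_2}\uparrow1$.
\end{proof}

\subsection{Positive energy}

\begin{proposition}\label{prop:energy}
A representation has positive energy if and only if it is finitely excited.
\end{proposition}
\begin{proof}
In a finitely excited representation the operators $H_X|_{\cK(X)}$, for finite $X$, are bounded, positive and consistent. They define a self-adjoint $\hat H\ge0$ which implements $\alpha_t$.

Conversely, let $\hat H\ge0$ implement $\alpha_t$, and let $\xi$ be a unit vector with spectral support in $[0,E_0]$. Put $\mu(L)=\sum_{f\cap B_L\ne\emptyset}\langle\xi,(1-P_f)\xi\rangle$. We show that $\mu$ is bounded. This gives $q_{B_L}\xi\to\xi$, which suffices because such vectors span a dense subspace.

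Let $D=B_L$. Define a channel $(k_i)$ in two steps. First measure all $P_f$ with $f\subset(\partial D)^+$. If $F$ is the set of faces with outcome $0$, apply Lemma~\ref{lem:fill} to the hole formed by the faces in $F$ and the complement of $(\partial D)^+$. The resulting hole has at most $16|F|+12$ sites in $D^+$. The expectation of $|F|$ is at most $\mu(L+1)-\mu(L-2)$. With $C=64J$ we obtain
\[ \sum_i\langle k_i\xi,H_Dk_i\xi\rangle\le C\big(1+\mu(L+1)-\mu(L-2)\big). \]
The $k_i$ commute with $h_f$ when $f\cap D=\emptyset$. Differentiating the covariance relation gives $\hat Hk_i\xi=k_i\hat H\xi+[H_D,k_i]\xi$, and so
\[ 0\le\sum_i\langle k_i\xi,\hat Hk_i\xi\rangle\le E_0+C\big(1+\mu(L+1)-\mu(L-2)\big)-\mu(L). \]
The nondecreasing function $m=\mu-E_0-C$ thus obeys $m(L+1)\ge(1+C^{-1})\,m(L-2)$ for large $L$. If it were ever positive, it would grow exponentially. But $\mu(L)=O(L^2)$.
\end{proof}

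\section{String operators}\label{sec:strings}

From here on the model is translation invariant. Then $P_f\ne1$ by (LTQO). A normal tracial state on a cone algebra would therefore vanish on all the projections \eqref{eq:tail}, which increase to $1$. So the cone algebras are infinite factors.

\subsection{Local moves}

\begin{lemma}\label{lem:logical}
Let $F$ be finite. There are $r$ with $F^+\subset B_r$ and a $*$-subalgebra $\cL\subset\cA_{B_r}$, with unit $z$, such that:
\begin{enumerate}
\item[(i)] $\cL$ commutes with $P_f$ when $f\cap F=\emptyset$, and restriction is an isomorphism $\cL\to\bigoplus_a\cB(\cK_a(F))$;
\item[(ii)] $zP_f=P_fz\in\cL$ when $f$ meets $F$;
\item[(iii)] $z\ge\Pi$, where $\Pi=\prod_{f\subset B_r\setminus F}P_f$.
\end{enumerate}
\end{lemma}
\begin{proof}
In $\bigoplus_a\pi_a$, finitely many operators $q_Fxq_F$ with $x$ local span $\bigoplus_a\cB(\cK_a(F))$. Multiply each $x$ on both sides by the $P_f$ for which $f$ meets the support of $x$ but not $F$. For large $r_0$ the results lie in the algebra $\cL_0$ of elements of $\cA_{B_{r_0}}$ that commute with all $P_f$ with $f\cap F=\emptyset$. So do the $P_f$ with $f$ meeting $F$. Restriction is then a surjective homomorphism on $\cL_0$. Its kernel is $(1-z)\cL_0$ for a central projection $z$, and $\cL=z\cL_0$ satisfies (i) and (ii).

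If (iii) failed for all $r\ge r_0$, compactness would give a state that vanishes on $z$ and equals $1$ on every $P_f$ with $f\cap F=\emptyset$. Its GNS representation is finitely excited, with cyclic vector in $\cK(F)$. But $z$ is the identity on $\cK(F)$ by Proposition~\ref{prop:complete}, a contradiction.
\end{proof}

\begin{lemma}\label{lem:move}
Let $X,X'$ be finite, with $\cK_a(X')\neq0$ for all $a$. Let $r$ and $\Pi$ be given by Lemma~\ref{lem:logical} for $F=X\cup X'$. Some channel in $\cA_{B_r}$ takes $X\cup Y$ to $X'\cup Y$ for every $Y$ disjoint from $B_r$.

If $\dim\cK_a(X)=\dim\cK_a(X')$ for all $a$, the channel can be a single unitary $u$ that commutes with $P_f$ when $f\cap F=\emptyset$ and satisfies $u(1-\Pi)=1-\Pi$.
\end{lemma}
\begin{proof}
Let $Q$ be the product of the $P_f$ for which $f$ meets $F$ but not $X$, and define $Q'$ likewise from $X'$. Then $zQ,zQ'\in\cL$ correspond to the projections onto $\bigoplus\cK_a(X)$ and $\bigoplus\cK_a(X')$. Hence there are $k_i\in\cL$ with $\sum k_i^*k_i=z$ and $k_iQ=Q'k_iQ$. Add $1-z$ to this family. A vector in $\cK(X\cup Y)$ is fixed by $Q$, $\Pi$ and $z$, so the channel maps it into $\cK(X'\cup Y)$. If the dimensions agree, a single unitary $k$ of $\cL$ suffices, and we put $u=k\Pi+1-\Pi$.
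\end{proof}

Fix $b\ge10$ such that the box $B=B_b$ has $\cK_a(B)\ne0$ for all $a$. Translations permute the finitely many classes $[\pi_a]$. So $\cK_a(B+v)\neq0$ for all $v\in\Z^2$, and there is $n\geq1$ such that $n\Z^2$ fixes every class. Therefore
\begin{equation}\label{eq:period}
\dim\cK_a(B+v)=\dim\cK_a(B)\qquad(v\in n\Z^2).
\end{equation}

\begin{proposition}\label{prop:gather}
There is $r_*$ with the following property. Let $S\subset\R^2$ be nonempty and connected, and let $X\subset S$ be a finite set of sites. There are a box $B+v\subset S^{+r_*}$ and a channel supported in $S^{+r_*}$ that takes $X\cup Y$ to $(B+v)\cup Y$ for every $Y$ disjoint from $S^{+r_*}$. Moreover, $\cH(X)\subset\cA^{\loc}_{S^{+r_*}}\Omega$.
\end{proposition}
\begin{proof}
Let $\mathbf e$ range over the four unit vectors along the axes. Let $r_1$ be a radius in Lemma~\ref{lem:move} for the \emph{hops} from $B$ to $B+n\mathbf e$. Choose a multiple $m>r_1+b$ of $n$, and let $r_2$ be a radius for the \emph{merges} from $B\cup(B+m\mathbf e)$ to $B$. Choose a multiple $\ell>r_2+b$ of $n$. Tile the plane by closed squares of side $\ell$. Cover $X$ by finitely many tiles that meet $S$ and have connected union.

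First apply Lemma~\ref{lem:fill} in each of these tiles, with $D$ a translate of $[2,\ell-2]^2$. The hole now lies within distance $2$ of the edges of the tiles.

Next apply it along each edge in turn. For the edge $[0,\ell]\times\{0\}$ use $D=[6,\ell-6]\times[-4,4]$, and similarly for the others. The long sides of $D$ are at distance $2$ from the $2$-neighbourhood of the edge, and the short sides lie within distance $6$ of its endpoints. By induction, the hole stays inside the $2$-neighbourhoods of the untreated edges together with the boxes $w+B_{6+j(w)}$. Here $w$ is a vertex and $j(w)\le4$ counts the treated edges at $w$. In the end the hole lies in the boxes $B+w$.

Choose a spanning tree of the edges. Carry the box at a leaf along its edge by hops until it is displaced by $m$ from the next box, then merge the two. Our choices of $m$ and $\ell$ keep all other boxes out of the range of each move. Repeat until one box $B+v$ remains. This proves the first claim for any $r_*\ge3\ell$.

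For the resulting channel and $\xi\in\cH(X)$, we have $\xi=\sum k_i^*(k_i\xi)$ with $k_i\xi\in\cH(B+v)$. Lemma~\ref{lem:logical}(i) and translation invariance give $\cH(B+v)\subset\cA_{B_r+v}\Omega$ for a fixed $r$. Enlarging $r_*$ gives the second claim.
\end{proof}

\subsection{Haag duality}

\begin{proposition}\label{prop:haag}
Let $s=2r_*+2$. If $S$ is a cone, or a nonempty convex set containing no line, then $\cR(S^c)'\subset\cR(S^{+s})$.
\end{proposition}
\begin{proof}
Both $S$ and $\Gamma=(S^{+s})^c$ are connected. We must show that $x\in\cR(S^c)'$ commutes with $y\in\cR(\Gamma^c)'$.

We have $x\Omega\in\cH(S)$, and $x\Omega$ is the limit of the vectors $q_{B_L}x\Omega\in\cH(S\cap B_{L+1})$. By Proposition~\ref{prop:gather}, $x\Omega=\lim a_j\Omega$ with $a_j\in\cA_{S^{+r_*}}$. Likewise $y\Omega=\lim b_k\Omega$ with $b_k\in\cA_{\Gamma^{+r_*}}$. Since $[x,b_k]=[y,a_j]=0$,
\[ xy\Omega=\lim_k\lim_ja_jb_k\Omega,\qquad yx\Omega=\lim_j\lim_ka_jb_k\Omega . \]
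By Lemma~\ref{lem:product}, the map $a\Omega\otimes b\Omega\mapsto ab\Omega$ is isometric for $a,b$ in these two algebras. The limits therefore agree, and $xy\Omega=yx\Omega$.

Now let $c=c_1c_2c_3$, with local factors supported in $S$, $S^{+s}\setminus S$ and $\Gamma$ respectively. Applying the above to $xc_1$ and $yc_3$ gives
\[ xyc\Omega=c_2(xc_1)(yc_3)\Omega=c_2(yc_3)(xc_1)\Omega=yxc\Omega. \]
The vectors $c\Omega$ span a dense subspace.
\end{proof}

\subsection{Carrying a hole to infinity}

Let $v\in n\Z^2$ have length greater than $2b+1$. By \eqref{eq:period}, Lemma~\ref{lem:move} gives a unitary $u\in\cA_{B_r}$ taking $B$ to $B+v$. Fix $w\in\Z^2$. Let $u_k,\Pi_k,X_k,D_k$ be the translates of $u,\Pi,B,B_r$ by $w+kv$. Note that $X_k^+\cup X_{k+1}^+\subset D_k$, and that convexity gives
\begin{equation}\label{eq:convex}
D_i\cap D_l\subset D_k\qquad(i\le k\le l).
\end{equation}
Put $U_k=u_{k-1}\cdots u_0$. For local $a$ the sequence $U_k^*aU_k$ is eventually constant. Hence
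\[ \sigma(a)=\lim_kU_k^*aU_k \]
defines an endomorphism of $\cA$. We call it the \emph{string operator} starting at $X_0$ with step $v$. It is the identity outside its \emph{support} $\bigcup_{k\ge0}D_k$. Every cone contains the support of some string operator.

If $Y$ is disjoint from the support, then
\begin{equation}\label{eq:carry}
U_k\,\cK(X_0\cup Y)\subset\cK(X_k\cup Y).
\end{equation}
In particular, $\pi(\sigma(P_f))$ fixes $\cK(X_0)$ for every $f$, so
\begin{equation}\label{eq:remove}
\langle\xi,\pi(\sigma(a))\xi\rangle=\omega(a)\qquad\text{for all unit vectors }\xi\in\cK(X_0).
\end{equation}

\begin{lemma}\label{lem:stringfinite}
The representation $\sigma$ of $\cA$ on $\cH$ is finitely excited.
\end{lemma}
\begin{proof}
Let $\xi\in\cH(Y)$ with $Y$ finite. Choose $j$ such that $Y\cap D_k=\emptyset$ for all $k\ge j$, and put $Y'=Y\cup X_0\cup\dots\cup X_j$. Then $U_j\xi\in\cH(Y')$. Write it as a finite sum of joint eigenvectors $\eta\in\cH(Y')$ of all the $P_f$.

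For such an $\eta$, let $k\ge j$ be the first index with $\Pi_k\eta=\eta$. The gates $u_j,\dots,u_{k-1}$ fix $\eta$. Suppose $P_f\eta=0$ and $f\cap X_k=\emptyset$. We claim that $f$ has a site outside $\bigcup_{l\ge k}D_l$. This is clear if $f$ meets $Y$. Otherwise $f$ meets some $X_i$ with $i\le j$, so $f\subset D_i$ and $f\cap X_{k+1}=\emptyset$. Since $\Pi_k\eta=\eta$, we have $f\not\subset D_k$, and \eqref{eq:convex} proves the claim.

Thus $\eta\in\cH(X_k\cup Y_\eta)$ for a set $Y_\eta\subset(Y')^+$ disjoint from $\bigcup_{l\ge k}D_l$. The remaining gates only carry the box, as in \eqref{eq:carry}. Hence $U_l\xi\in\cH(X_l\cup(Y')^+)$ for all large $l$, and $\sigma(P_f)\xi=\xi$ whenever $f$ is disjoint from $(Y')^+$. Such vectors $\xi$ are dense.
\end{proof}

\subsection{Superselection criterion}

\begin{proposition}\label{prop:criterion}
Every finitely excited representation is an anyon representation.
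\end{proposition}
\begin{proof}
Given a cone $\Lambda$, take a string operator supported outside it. By \eqref{eq:remove}, $\omega|_{\cA_\Lambda}$ is a vector state of each $\pi_a|_{\cA_\Lambda}$. These are factor representations, so they are quasi-equivalent to the vacuum representation of $\cA_\Lambda$. By Proposition~\ref{prop:complete}, the same holds for any finitely excited $\pi$.

Apply this also to a cone $\Lambda'$ disjoint from $\Lambda$. The commutants of $\pi(\cA_\Lambda)$ and $\cA_\Lambda$ then both contain a copy of the infinite factor $\cR(\Lambda')$. Quasi-equivalent factor representations on separable spaces with infinite commutants are unitarily equivalent.
\end{proof}

\section{Conjugates and modularity}\label{sec:modular}

\subsection{Subfactors and fusion categories}

We use the following known facts. Factors are infinite, with separable predual. The category $\End(M)$ consists of the normal unital endomorphisms of $M$. We identify $\rho\in\End(M)$ with the bimodule $L^2(M)$ whose left action is twisted by $\rho$. For a unitary fusion category, $\dim\cC=\sum_{X\in\Irr\cC}d(X)^2$. A unitary braided fusion category is \emph{modular} if the unit is the only simple object whose double braiding with every object is trivial.

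\begin{enumerate}
\item[(F1)] An endomorphism $\rho$ has a conjugate if and only if there are a normal conditional expectation $E:M\to\rho(M)$ and $c>0$ with $E(x)\ge cx$ for $x\ge0$. It then has finite dimension $d(\rho)$ and is a finite sum of irreducibles with conjugates. The dimension is additive, and multiplicative under composition and external tensor products \cite{Lon,LR}.
\item[(F2)] Let $\iota:N\to M$ be an inclusion with a faithful normal conditional expectation $E$. The canonical endomorphism $\iota\bar\iota$ is the bimodule obtained by completing $M\otimes L^2(M)$ for the form $\langle x\otimes\xi,y\otimes\eta\rangle=\langle\xi,E(x^*y)\eta\rangle$. If $\iota\bar\iota$ has finite dimension, so does $\iota$ \cite{Lon,LR}.
\item[(F3)] If a full fusion subcategory $\mathcal F\subset\End(M)$ contains $\iota\bar\iota$, then the subobjects of the $\bar\iota\rho\iota$ with $\rho\in\mathcal F$ form a fusion category of dimension $\dim\mathcal F$ \cite{Mug,ENO}.
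\item[(F4)] We have $\dim Z(\cC)=(\dim\cC)^2$ \cite{Mug}. A braided tensor functor from a modular category to a braided fusion category is fully faithful \cite[Corollary 3.26]{DMNO}.
\end{enumerate}

By Proposition~\ref{prop:haag} the category $\SSS$ is defined. By Lemma~\ref{lem:stringfinite} and Proposition~\ref{prop:criterion}, it contains the string operators supported in allowed cones.

Write $(x_1,x_2)$ for coordinates, and put $W=\{x_2>0\}$ and $W_s=\{x_2>s\}$. Every object is equivalent to one localized in $W_s$. By Haag duality, such objects map $\cR(W)$ into itself and their intertwiners lie in $\cR(W)$. Conversely, an intertwiner in $\cR(W)$ between their restrictions commutes with $\cA_{W^c}$, so it is a morphism of $\SSS$. Restriction is thus a fully faithful tensor functor into $\End(\cR(W))$.

\subsection{Conjugates}

The next argument parallels the index bound for localized endomorphisms of Cuntz algebras \cite{CP}.

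\begin{lemma}\label{lem:index}
A string operator $\sigma$ supported in $W_s$ has a conjugate in $\End(\cR(W))$.
\end{lemma}
\begin{proof}
Let $\tau_k$ be the normalized partial trace over $D_k$. It is the average of $\nu^{2|D_0|}$ unitary conjugations, one of which is the identity. Put $c=\nu^{-2|D_0|}$ and
\[ E_k(x)=U_k^*\,\tau_k(U_kxU_k^*)\,U_k\qquad(x\in\cA_W). \]
These maps are unital and completely positive, and $E_k(x)\ge cx$ for $x\ge0$.

Let $x,a,a'\in\cA_W^{\loc}$ and let $k$ be large. By \eqref{eq:convex}, $y=\tau_k(U_kxU_k^*)$ is supported outside $\bigcup_{l\ge k}D_l$, so $E_k(x)=\sigma(y)$. Also $E_k(\sigma(a)x\sigma(a'))=\sigma(a)E_k(x)\sigma(a')$. A pointwise weak$^*$ cluster point $E:\cA_W\to\sigma(\cR(W))$ is therefore $\sigma(\cA_W)$-bimodular and obeys the same lower bound.

Extend $E$ normally to $\cA_W^{**}$ and restrict it to the direct summand $\cR(W)$. The resulting map $E'$ is normal, completely positive and $\sigma(\cR(W))$-bimodular, and $E'(x)\ge cx$ for $x\geq0$. The element $E'(1)$ is central in $\sigma(\cR(W))$, hence a scalar in $[c,1]$. Apply (F1) to $E'/E'(1)$.
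\end{proof}

\begin{proposition}\label{prop:fusion}
$\SSS_f$ is a unitary braided fusion category.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:index}, $\sigma$ is a finite sum of irreducible objects $\sigma_j$ of $\SSS$, each with a conjugate $\bar\sigma_j$ in $\End(\cR(W))$. Let $\rho$ be irreducible and localized in $W_s$. By \eqref{eq:remove}, $\rho\sigma$ contains the vacuum. So $\Hom(\bar\sigma_j,\rho)\cong\Hom(\id,\rho\sigma_j)\ne0$ for some $j$. Thus $\rho\cong\bar\sigma_j$, and $\rho$ has the conjugate $\sigma_j$ in $\SSS_f$. Products of irreducibles have finite dimension, so they lie in $\SSS_f$. There are finitely many irreducibles by Proposition~\ref{prop:complete}.
\end{proof}

\subsection{Nondegeneracy of the braiding}

\begin{lemma}\label{lem:rep}
Suppose a cone $\Lambda$ contains the support of a string operator starting at $X_0$. Then each $\pi_a$ is equivalent to some $\rho$ localized in $\Lambda$ with $\rho(P_f)\Omega=\Omega$ whenever $f\cap X_0=\emptyset$.
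\end{lemma}
\begin{proof}
We may assume that $\pi_a$ acts on $\cH$ and is localized in $\Lambda$. Take a unit vector $\xi\in\cK_a(X_0)$. By \eqref{eq:remove}, $y\Omega\mapsto y\xi$ for $y\in\cA_{\Lambda^c}$ defines a partial isometry in the infinite factor $\cR(\Lambda^c)'$. Pick a face $f\subset\Lambda\setminus X_0$. The initial and final projections are orthogonal to $1-P_f$ and $\pi_a(1-P_f)$ respectively. These two are nonzero projections in unital matrix subalgebras of $\cR(\Lambda^c)'$, so they are infinite. The partial isometry therefore extends to a unitary $u\in\cR(\Lambda^c)'$. Put $\rho=u^*\pi_a(\cdot)u$.
\end{proof}

\begin{proposition}\label{prop:modular}
$\SSS_f$ is modular.
\end{proposition}
\begin{proof}
Suppose $\rho$ is irreducible, is not the vacuum, and has trivial double braiding with all of $\SSS_f$. We construct a loop operator that detects $\rho$, and then show that it cannot do so.

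\emph{Geometry.} Fix admissible steps $v_\pm$ in the directions $(\pm1,1)$. Choose $t>r_*$ such that string operators with these steps, starting at boxes inside $\{|x_2|\le r_*\}$, are supported in $\{x_2>-t\}$. Put $W'=\{x_2>-t-s\}$. Let $\Lambda$ be a narrow upward cone centered on the vertical axis. Place its apex so low that $\Lambda$ supports a string operator starting at a box $X_0$ at distance at least $2$ from $W'$. Take $\rho$ as in Lemma~\ref{lem:rep}. By \eqref{eq:KL} and normality,
\begin{equation}\label{eq:same}
\|\rho(y)\Omega\|=\|y\Omega\|\qquad(y\in\cR(W')).
\end{equation}

\emph{A loop operator.} Let $L$ be large. Lemma~\ref{lem:logical} gives a local operator which, on vectors with hole $B_L$, acts as $1$ in the vacuum representation and as $0$ in $\rho$. Average it over the unitary group of $\cA_{B_L}$. This keeps both properties and moves its support $Y$ outside $B_L$. Multiply it on both sides by $P_Y$. We obtain an operator $g$ on an annulus $B_{L'}\setminus B_{L-1}$ which commutes with every $P_f$ and satisfies
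\begin{equation}\label{eq:detect}
g\Omega=\Omega,\qquad\rho(g)\Omega=0 .
\end{equation}
Write $g=\sum_jy_jy_j'$, where the $y_j$ are the slices of $g$ in the part $x_2\ge0$ of the annulus. For large $L$ the lower part misses $\Lambda$, so $\rho(y'_j)=y'_j$. To contradict \eqref{eq:detect}, it now suffices to show $\rho(y)\Omega=y\Omega$ for each $y=y_j$.

\emph{Half a loop creates a pair of anyons.} Let $S_\pm=\{(x_1,0):L\le\pm x_1\le L'\}$. Every face meeting both parts of the annulus meets $S_-\cup S_+$. Hence $y\Omega\in\cH(S_-\cup S_+)$. Two applications of Proposition~\ref{prop:gather} give a channel $(k_i)$ in $(S_-\cup S_+)^{+r_*}$ that takes this hole to two boxes. Let $\sigma_\pm$ be the string operators starting at these boxes with steps $v_\pm$. They belong to $\SSS_f$ by Lemma~\ref{lem:index} and translation invariance. For large $L$ we have $\rho(k_i)=k_i$, and $\sigma_-$ and $\sigma_+$ are localized in cones far to the left and far to the right of $\Lambda$.

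By \eqref{eq:carry}, every $\sigma_-\sigma_+(P_f)$ fixes $k_iy\Omega$. So there are $R_i\in\Hom(\id,\sigma_-\sigma_+)$ with $R_i\Omega=k_iy\Omega$. By Haag duality $R_i\in\cR(W')$.

By \eqref{eq:braiding}, $\varepsilon(\rho,\sigma_+)=1$ and $\varepsilon(\sigma_-,\rho)=1$. The hypothesis on $\rho$ gives $\varepsilon(\rho,\sigma_-)=1$, and hence $\varepsilon(\rho,\sigma_-\sigma_+)=1$. Naturality of the braiding now reads $\rho(R_i)=R_i$. The operator $\tilde y=\sum k_i^*R_i\in\cR(W')$ thus satisfies $\rho(\tilde y)=\tilde y$ and $\tilde y\Omega=y\Omega$. Applying \eqref{eq:same} to $y-\tilde y$ gives $\rho(y)\Omega=\rho(\tilde y)\Omega=y\Omega$.
\end{proof}

\section{The Drinfeld center}\label{sec:center}

\subsection{Cutting along a half-strip}

Let $h$ be an integer much larger than $s$, and put $T=[-1,1]\times[h,\infty)$. Let $\Lambda_-$ be the cone with apex $(-h,h)$ and polar angles between $100^\circ$ and $110^\circ$. Let $\Delta_-$ be the cone with apex $(-2h,h)$ and angles between $130^\circ$ and $140^\circ$. Let $\Lambda_+,\Delta_+$ be their mirror images in the vertical axis. Split $W\setminus T$ into its part $W_-$ with $x_1\le0$ and its part $W_+$ with $x_1>0$.

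Let $\cT_\pm$ be the algebra of local operators on the column $\{\pm1\}\times[h,\infty)$ that commute with all $P_f$ with $f\subset T$. Define
\[ p=\prod_{f\subset T}P_f,\qquad\cN_\pm=(\cT_\pm\cup\cA_{W_\pm})'',\qquad\cN=\cN_-\vee\cN_+\subset\cR(W). \]
The projection $p\in\cR(T)$ fixes $\Omega$ and commutes with $\cN$.

By Lemma~\ref{lem:product}, $\omega$ is a product state between $W\cap\{x_1<0\}$ and $W\cap\{x_1>0\}$. The factor generated by these two regions acts faithfully on the cyclic subspace of $\Omega$. It is therefore the spatial tensor product of their algebras. Adding the finitely many sites of $W_-$ on the axis preserves this, so
\begin{equation}\label{eq:split}
\cN\cong\cN_-\,\bar\otimes\,\cN_+ .
\end{equation}

Let $\mathcal G$ be the $*$-algebra generated by $\cT_-$, $\cT_+$, $\cA_{T^c}^{\loc}$ and the $P_f$ with $f\subset T$. Writing $o=(0,h)$, we have
\begin{equation}\label{eq:G}
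P_f\in\mathcal G\qquad\text{whenever }o\notin f .
\end{equation}
Indeed, if $f\not\subset T$ and $o\notin f$, then $f\cap T$ lies in one outer column of $T$. The slices of $P_f$ in $T$ commute with the constraints inside $T$, so they lie in $\cT_-$ or $\cT_+$.

Fix representatives $\rho_a$ of the irreducible sectors, localized in $\Lambda_-$.

\begin{lemma}\label{lem:expectation}
There are a countable family $(\rho_j)$ drawn from the $\rho_a$ and operators $V_j\in\cR(W)$, with $\rho_j(x)V_j=V_jx$ for $x\in\mathcal G$, such that
\[ \Phi(x)=\sum_jV_j^*\rho_j(x)V_j \]
is a normal conditional expectation of $p\cR(W)p$ onto $\cN p$.
\end{lemma}
\begin{proof}
The algebra $(\cT_-\cup\cT_+)''p$ is generated by an increasing sequence of finite dimensional algebras, so it is injective. Let $E_T$ be a conditional expectation onto it from $\cB(p\cH)$, not necessarily normal. Its range commutes with $\cA_{T^c}$. Hence
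\[ \Phi(ab)=E_T(pap)\,b\qquad(a\in\cA_T,\ b\in\cA_{T^c}) \]
defines a completely positive map on $\cA$. It maps $\cA_W$ into $\cN p$, and $\Phi(x)=xp$ for $x\in\mathcal G$.

Let $\Phi=V^*\pi(\cdot)V$ be a minimal Stinespring dilation. For $x\in\mathcal G$, expanding $(\pi(x)V-Vx)^*(\pi(x)V-Vx)$ gives $0$, so $\pi(x)V=Vx$. Let $a,b$ be local. By \eqref{eq:G}, $\pi(P_f)$ fixes $\pi(a)Vb\Omega$ whenever $f$ avoids $o$ and the supports of $a$ and $b$. These vectors span a dense subspace, so $\pi$ is finitely excited.

By Propositions~\ref{prop:complete} and \ref{prop:criterion}, we may write $\pi=\bigoplus_j\rho_j$ and $V=(V_j)$. Each $V_j$ commutes with all local operators outside $T\cup\Lambda_-\subset W_s$, so $V_j\in\cR(W)$. The stated formula therefore extends $\Phi|_{\cA_W}$ to a normal map on $\cR(W)$. By normality, it has range in $\cN p$, is $\cN$-bimodular, and satisfies $\Phi(p)=p$.
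\end{proof}

\subsection{A subfactor of finite index}

Let $\mathcal Z$ be the relative commutant of $\cN p$ in $p\cR(W)p$. It commutes with $\mathcal G$, and in particular with $\cA_{T^c}$. So $\mathcal Z\subset\cR(T^{+s})$, and objects localized in $\Lambda_-$ or $\Lambda_+$ fix $\mathcal Z$ pointwise.

Since $\sum_j\|V_j\Omega\|^2=1$, some $V_j\Omega$ is nonzero. By \eqref{eq:G}, it lies in the space of vectors fixed by $p$ and by all $\rho_j(P_f)$ with $o\notin f$. This space is finite dimensional by Proposition~\ref{prop:complete}. It is invariant under $\mathcal Z=\rho_j(\mathcal Z)$, because $\mathcal Z$ commutes with these $P_f$. Thus $\mathcal Z$ acts on it through a finite dimensional direct summand. We may therefore choose a minimal projection $e\in\mathcal Z$ with $eV_j\Omega\neq0$. Then $\Phi(e)\ne0$. Put
\[ M=e\cR(W)e,\qquad N=\cN e,\qquad N_\pm=\cN_\pm e, \]
and let $\iota:N\to M$ be the inclusion.

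Minimality of $e$ gives $N'\cap M=\C e$. Hence $N$, $N_-$ and $N_+$ are factors. They are infinite, as they contain copies of cone algebras. Each $N_\pm$ is isomorphic to a direct summand of $\cN_\pm$. By \eqref{eq:split}, $N$ is a normal quotient of the factor $N_-\bar\otimes N_+$, so
\begin{equation}\label{eq:splitN}
N\cong N_-\,\bar\otimes\,N_+ .
\end{equation}

An object $\rho$ localized in $W_s$ with $\rho(e)=e$ restricts to an endomorphism of $M$. Take an isometry $w\in\cR(W)$ with $ww^*=e$. Under the isomorphism $x\mapsto w^*xw$ from $M$ to $\cR(W)$, this restriction is equivalent to $\rho$ through the unitary $w^*\rho(w)$. Thus the restrictions of finite objects generate a full subcategory $\mathcal F\subset\End(M)$ equivalent to $\SSS_f$.

\begin{proposition}\label{prop:canonical}
The inclusion $\iota$ has finite dimension, and $\iota\bar\iota\in\mathcal F$.
\end{proposition}
\begin{proof}
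The element $\Phi(e)$ is central in $\cN p$, so $\Phi(e)e=\lambda e$ for a scalar $\lambda$. Applying $\Phi$ gives $\Phi(e)^2=\lambda\Phi(e)$, so $\lambda>0$. With $w_j=\lambda^{-1/2}eV_je$, the map
\[ E(x)=\lambda^{-1}\Phi(x)e=\sum_jw_j^*\rho_j(x)w_j \]
is a normal conditional expectation of $M$ onto $N$. It is faithful, because its support lies in $N'\cap M$. Each $w_j$ belongs to
\[ \Hom(\iota,\rho_j\iota)=\{t\in M:\ tx=\rho_j(x)t\text{ for all }x\in N\}. \]

The space $\Hom(\iota,\rho_a\iota)$ has the inner product $t^*t'\in N'\cap M=\C e$. We claim that it is finite dimensional. Let $E_a:M\to\rho_a(M)$ and $c>0$ be as in (F1). For a unit vector $t$, the projection $tt^*$ commutes with $\rho_a(N)$. So $E_a(tt^*)\in\rho_a(N'\cap M)$ is a scalar, and it is at least $c$. Orthonormal vectors give orthogonal projections, so there are at most $1/c$ of them.

Expand the $w_j$ in orthonormal bases $(t_{ak})_k$ of these finitely many spaces. Since $\sum w_j^*w_j=e$, we get a finite sum $E(x)=\sum_{a,k,l}c^a_{kl}\,t_{ak}^*\rho_a(x)t_{al}$ with positive matrices $c^a$. After diagonalizing them, we may assume that the sum over $j$ is finite. The map $x\otimes\xi\mapsto(\rho_j(x)w_j\xi)_j$ embeds the bimodule of (F2) isometrically into $\bigoplus_j\rho_j$. Hence $\iota\bar\iota\in\mathcal F$, and $\iota$ has finite dimension.
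\end{proof}

\subsection{The two boundary categories}

Let $\rho\in\SSS_f$ be localized in $\Lambda_-$. It fixes $e$, $\cN_+$ and $\cT_-$, and it maps $\cA_{W_-}$ into $\cR(W_-)$. So it restricts to an endomorphism $F_-(\rho)$ of $N_-$ and is the identity on $N_+$. Intertwiners between such objects lie in $\cR(W_-)$, and we put $F_-(t)=te$. These objects form a subcategory equivalent to $\SSS_f$, on which $F_-$ is a unitary tensor functor.

Let $\cC_-\subset\End(N_-)$ be the full subcategory of subobjects of the $F_-(\rho)$. By Proposition~\ref{prop:fusion} it is a unitary fusion category. Define $F_+$ and $\cC_+$ in the same way from $\Lambda_+$.

\begin{lemma}\label{lem:upper}
$\dim\cC_-\cdot\dim\cC_+\le\dim\SSS_f$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:canonical} and (F3), the subobjects of the $\bar\iota\rho\iota$ with $\rho\in\mathcal F$ form a fusion category $\mathcal D\subset\End(N)$ of dimension $\dim\SSS_f$. Let $\rho_\pm$ be localized in $\Lambda_\pm$. Under \eqref{eq:splitN},
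\[ \rho_-\rho_+\,\iota=\iota\circ\big(F_-(\rho_-)\otimes F_+(\rho_+)\big). \]
Since $\bar\iota\iota$ contains the identity, $F_-(\rho_-)\otimes F_+(\rho_+)$ lies in $\mathcal D$. So $\mathcal D$ contains $X\otimes Y$ for all $X\in\Irr\cC_-$ and $Y\in\Irr\cC_+$. These are irreducible and pairwise inequivalent, with dimensions $d(X)d(Y)$.
\end{proof}

\begin{lemma}\label{lem:central}
$F_-$ lifts to a unitary braided tensor functor $\SSS_f\to Z(\cC_-)$. Likewise $F_+$ lifts to $Z(\cC_+)$ when the braiding of $\SSS_f$ is reversed.
\end{lemma}
\begin{proof}
Let $\rho,\sigma,\sigma'\in\SSS_f$ be localized in $\Lambda_-$. We show that the braiding is natural for every $t\in\Hom(F_-(\sigma),F_-(\sigma'))\subset N_-$, including those that do not come from $\SSS_f$.

Such a $t$ commutes with $\cA_{W_-\setminus\Lambda_-}$ by the intertwining relation. It commutes with $\cA_{W_+}$ and $\cA_{W^c}$ because it lies in $N_-$. Proposition~\ref{prop:haag} gives $t\in\cR(S^{+s})$, where $S$ is the convex hull of $T\cup\Lambda_-$. The set $S^{+s}$ is disjoint from $\Delta_-$.

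Let $u$ be a unitary intertwiner from $\rho$ to some $\hat\rho$ localized in $\Delta_-$. Then $\hat\rho(t)=t$. Proposition~\ref{prop:haag} for the convex hull of $\Delta_-\cup\Lambda_-$ gives $u\in\cR(W_-)\subset\cN_-$. Therefore
\[ \varepsilon(\rho,\sigma')\rho(t)=\sigma'(u^*)\,u\rho(t)=\sigma'(u^*)\,tu=t\,\sigma(u^*)u=t\,\varepsilon(\rho,\sigma). \]
The unitaries $\varepsilon(\rho,\sigma)e$ are thus natural on the full subcategory of $\cC_-$ with objects $F_-(\sigma)$, and they extend uniquely to subobjects. The hexagon identity in $\sigma$ makes this extension a unitary half-braiding on $F_-(\rho)$. Naturality and the hexagon identity in $\rho$ make the lift a tensor functor, and it is braided by construction. The argument for $F_+$ is the mirror image.
\end{proof}

\subsection{Proof of the classification theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) The cone algebras were shown to be infinite at the start of Section~\ref{sec:strings}. Haag duality is Proposition~\ref{prop:haag}, and the bound on the number of sectors is Proposition~\ref{prop:complete}.

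By Proposition~\ref{prop:modular} and (F4), both functors of Lemma~\ref{lem:central} are fully faithful. Hence $\dim\SSS_f\le(\dim\cC_\pm)^2$. Together with Lemma~\ref{lem:upper}, this forces
\[ \dim\SSS_f=(\dim\cC_-)^2=\dim Z(\cC_-). \]
A full fusion subcategory of the same dimension contains every simple object. So $\SSS_f\to Z(\cC_-)$ is a unitary braided equivalence.

(b) Each of the three conditions is equivalent to being finitely excited, by Propositions~\ref{prop:complete}, \ref{prop:energy} and \ref{prop:criterion}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:LW}]
Levin-Wen models satisfy the hypothesis of Remark~\ref{rem:blocking} by \cite[Theorem 4.8]{JNPW}, so Theorem~\ref{thm:main} applies to them. Given bounded spread Haag duality, the model over $\cC$ has $\SSS_f\simeq Z(\cC)$ by \cite{BK2}. Thus every center occurs, with a product state realizing the trivial one. By \cite{BK1}, the irreducible anyon sectors of that model are the $[\pi^X]$ with $X\in\Irr Z(\cC)$. The GNS representation of a ground state has positive energy, so the second claim follows from Theorem~\ref{thm:main}(b).
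\end{proof}

\end{document}
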